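\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prob}[thm]{Problem}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bom}{\overline{\omega}}

\title[Min-max widths and eigenvalues]{Min-max widths and eigenvalues on
manifolds of nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

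\begin{abstract}
We determine the volume spectrum of a closed manifold of nonnegative Ricci
curvature up to universal constants. The $k$-th min-max width, divided by the
volume, is equivalent to the square root of the largest $k$-th eigenvalue of a
membrane whose mass occupies at least half of the manifold. The constants depend
neither on $k$ nor on the dimension. The ordinary $k$-th eigenvalue can be used
instead on homogeneous manifolds, but not in general. We also show that the
$k$-th width is determined by the concentration of $k$-parameter families of
Lipschitz functions, which gives a version of E.~Milman's theorem for every
index. The main tool is a dimension-free differential inequality for Allen-Cahn
min-max values.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Min-max widths and eigenvalues}
Let $M$ be a closed connected Riemannian manifold of dimension $n\geq 3$, and put
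$\mu:=\vol/\vol(M)$. We write $\Delta=\dv\nabla$, denote the eigenvalues of
$-\Delta$ by $0=\lambda_0(M)<\lambda_1(M)\leq\lambda_2(M)\leq\cdots$, and set
\begin{align*}
 D(u):=\int_M|\nabla u|^2d\mu .
\end{align*}
By Almgren's work \cite{alm}, the space of mod $2$ boundaries of dimension $n-1$
in $M$ is weakly homotopy equivalent to $\R P^\infty$. A continuous family of such
boundaries, with no concentration of mass, is a \emph{$k$-sweepout} if it detects
the $k$-th power of the generator of the mod $2$ cohomology. The
\emph{$k$-th width} $\omega_k(M)$ is the infimum, over all $k$-sweepouts, of the
largest area in the family (see \cite{guth,mn}). The sequence
$(\omega_k(M))_{k\geq1}$ is the \emph{volume spectrum}. We normalize it as
\begin{align*}
 \bom_k(M):=\omega_k(M)/\vol(M).
\end{align*}

Gromov \cite{gro88,gro17} introduced the volume spectrum as a nonlinear analogue
of the spectrum of the Laplacian, and the two have been expected to be related
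(see \cite{neves}). We study the following non-asymptotic, dimension-free form of
this question.

\begin{prob}\label{prob}
Can $\bom_k(M)$ be computed, up to universal constants, from a linear eigenvalue
problem when $M$ has nonnegative Ricci curvature?
\end{prob}

Gromov and Guth \cite{gro88,guth} proved that $\omega_k(M)$ has order $k^{1/n}$,
with constants depending on $M$. Liokumovich, Marques and Neves \cite{lmn} proved
a Weyl law as $k\to\infty$. Under nonnegative Ricci curvature, Glynn-Adey and
Liokumovich \cite[Theorem 7.1]{gal} obtained
\begin{align}\label{eq:gal}
 \omega_k(M)\leq C(n)\,k^{1/n}\vol(M)^{(n-1)/n};
\end{align}
see also Sabourau \cite{sab}. This bound is one-sided, depends on the dimension,
and is far from sharp when $M$ is collapsed. The natural candidate for a link with
the Laplacian is the sweepout by nodal sets of combinations of the first $k+1$
eigenfunctions, but Talipov \cite{tal} showed that it need not be asymptotically
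optimal.

We answer Problem \ref{prob} by letting the mass of the membrane vary, as in
Krein's extremal problems \cite{krein}.

\begin{dfn}[Krein eigenvalues]
For a Borel set $A\subseteq M$ of positive measure, put
\begin{align*}
 \lambda_k(M,A):=\inf_{E}\sup_{u\in E\setminus\{0\}}\frac{D(u)}{\int_Au^2d\mu},
\end{align*}
where $E$ ranges over the $(k+1)$-dimensional subspaces of $H^1(M)$, and the
quotient is $+\infty$ if its denominator vanishes. Thus $\lambda_k(M,A)$ is the
$k$-th eigenvalue of the problem $-\Delta u=\lambda 1_Au$. We define
\begin{align*}
 \Lambda_k(M):=\sup\{\lambda_k(M,A)\mid \mu(A)\geq1/2\}.
\end{align*}
\end{dfn}

Taking $A=M$ shows that $\Lambda_k(M)\geq\lambda_k(M)$. Throughout the paper $c$
and $C$ denote positive universal constants. In particular they do not depend on
$M$, $n$ or $k$. Our main result is the following.

\begin{thm}\label{main}
If $M$ has nonnegative Ricci curvature, then for every $k\geq1$
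\begin{align*}
 c\sqrt{\Lambda_k(M)}\leq\bom_k(M)\leq C\sqrt{\Lambda_k(M)}.
\end{align*}
\end{thm}

Some curvature assumption is needed. Attach to a fixed manifold a thin tube of
length $L$ which carries nine tenths of the total volume. Every sweepout bisects a
fixed ball, so $\bom_1$ stays bounded below as $L\to\infty$. On the other hand,
testing with the constants and the axial coordinate gives $\Lambda_1\leq CL^{-2}$.

It is also necessary to use $\Lambda_k$ rather than $\lambda_k$.

\begin{prop}\label{example}
For every $n\geq3$ there is a metric of nonnegative sectional curvature on $S^n$
with $\bom_n\geq cn\sqrt{\lambda_n}$.
\end{prop}

The upper bound is the harder half of Theorem \ref{main}. A sweepout has to divide
all of $M$ into two sides for every value of the parameter, and covering arguments
achieve this only with a loss depending on $n$. We show that it suffices to divide
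a fixed small fraction of $M$, which may depend on the parameter. This is deduced
from a differential inequality for Allen-Cahn min-max values (Theorem \ref{key}).

\subsection{Concentration of families of Lipschitz functions}
Under nonnegative Ricci curvature, the Cheeger constant, $\sqrt{\lambda_1(M)}$ and
the inverse of the concentration scale of Lipschitz functions agree up to universal
constants. This combines results of Cheeger, Gromov-V.~Milman \cite{gm}, Buser
\cite{buser}, Ledoux \cite{led} and E.~Milman \cite{mil09,mil11}. To state a version
for all indices we use the following quantity.

\begin{dfn}[Concentration widths]
For $0<\kappa<1$, let $r_k(M;\kappa)$ be the supremum of those $r>0$ for which there
is an odd continuous map $x\mapsto f_x$ from $S^k$ to $C(M)$ such that every $f_x$
is $1$-Lipschitz and satisfies $\mu(|f_x|\geq r)\geq\kappa$.
\end{dfn}

\begin{thm}\label{conc}
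If $M$ has nonnegative Ricci curvature, then for all $k\geq1$ and $0<\kappa<1$
\begin{align*}
 \frac{c(1-\kappa)}{\bom_k(M)}\leq r_k(M;\kappa)\leq\frac{C}{\kappa^{7/2}\,\bom_k(M)}.
\end{align*}
\end{thm}

Thus $\bom_k$, $\sqrt{\Lambda_k}$ and $1/r_k(\,\cdot\,;1/2)$ are equivalent,
uniformly in $k$ and $n$.

\subsection{Applications}
On homogeneous manifolds the two spectra agree up to universal constants.

\begin{cor}\label{homog}
If $M$ is homogeneous and has nonnegative Ricci curvature, then
$c\sqrt{\lambda_k(M)}\leq\bom_k(M)\leq C\sqrt{\lambda_k(M)}$ for every $k\geq1$.
\end{cor}

We also obtain the optimal order of the constant in (\ref{eq:gal}).

\begin{cor}\label{volume}
If $M$ has nonnegative Ricci curvature, then for every $k\geq1$
\begin{align*}
 \omega_k(M)\leq C\sqrt n\,k^{1/n}\vol(M)^{(n-1)/n}.
\end{align*}
The reverse inequality, with $c$ in place of $C$, holds for all large $k$.
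\end{cor}

Finally, widths of manifolds of different dimensions can be compared.

\begin{cor}\label{stable}
Let $M$ and $N$ be closed connected manifolds of nonnegative Ricci curvature and of
dimensions at least $3$. Suppose that an $L$-Lipschitz map $F:M\to N$ satisfies
$\mu_M(F^{-1}(B))\geq\mu_N(B)-1/2$ for all Borel sets $B\subseteq N$. Then
$\bom_k(M)\leq CL\,\bom_k(N)$ for every $k\geq1$.
\end{cor}

\subsection{Organization of the paper}
Section \ref{sec:pre} states the known results that we use. Theorem \ref{main} is
proved in Section \ref{sec:main} and Theorem \ref{conc} in Section \ref{sec:conc}.
The corollaries and Proposition \ref{example} are proved in Section \ref{sec:app}.
Section \ref{sec:q} lists some questions.

\section{Preliminaries}\label{sec:pre}
From now on $M$ has nonnegative Ricci curvature. Integrals and norms are taken with
respect to $\mu$ unless another measure is shown. We drop $M$ from the notation when
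no confusion can arise.

\subsection{Allen-Cahn min-max values}
Let $W(s):=(1-s^2)^2/4$ for $|s|\leq1$ and $W(s):=(|s|-1)^2$ for $|s|\geq1$. For
$\e>0$ and $u\in H^1=H^1(M)$ put
\begin{align*}
 J_\e(u):=\frac{\e^2}{2}D(u)+\int W(u).
\end{align*}
The usual Allen-Cahn energy is $E_\e=\vol(M)J_\e/\e$. The truncation
$T(u):=\max\{-1,\min\{1,u\}\}$ is an odd continuous map of $H^1$ which does not
increase $J_\e$. Hence the min-max values below do not depend on the choice of $W$
outside $[-1,1]$.

The functional $J_\e$ is even, coercive and of class $C^1$. It satisfies the
Palais-Smale condition, because $W'$ is Lipschitz and $H^1\subset L^2$ is compact.
By the maximum principle and elliptic regularity, a critical point other than the
constants $\pm1$ is smooth and satisfies
\begin{align}\label{eq:ac}
 \e^2\Delta u=u^3-u,\qquad |u|<1.
\end{align}

\begin{dfn}[Admissible families]
A nonempty family $\cF$ of nonempty compact subsets of $H^1$ is \emph{admissible} if
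$\eta(K)\in\cF$ whenever $K\in\cF$ and $\eta:H^1\to H^1$ is odd and continuous with
$\eta(1)=1$. We put
\begin{align*}
 g_{\cF}(\e):=\inf_{K\in\cF}\max_KJ_\e,\qquad
 w(\cF):=\limsup_{\e\to0}\frac{g_{\cF}(\e)}{\e}.
\end{align*}
\end{dfn}

Recall that the $\mathbb Z_2$ cohomological index \cite{fr} of a symmetric compact
set not containing $0$ does not decrease under odd continuous maps, and that $S^k$
has index $k+1$. We use three admissible families:
\begin{itemize}
\item $\cF_k$ consists of the symmetric compact sets which either contain $0$ or
have index at least $k+1$;
\item $\cS_k\subseteq\cF_k$ consists of the images of odd continuous maps
$S^k\to H^1$;
\item $\cP$ consists of the images of continuous paths from the constant $1$ to the
constant $-1$.
\end{itemize}

\begin{thm}[{Gaspar-Guaraco \cite{gg}, Dey \cite[Theorems 1.1 and 1.2]{dey}}]
Let $c_\e(k)$ be the infimum of $\max_KE_\e$ over the symmetric compact sets
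$K\subset H^1\setminus\{0\}$ of index at least $k+1$. On every closed manifold of
dimension at least $3$,
\begin{align*}
 \lim_{\e\to0}c_\e(k)=\omega_k\int_{-1}^1\sqrt{2W(s)}\,ds=\frac{2\sqrt2}{3}\,\omega_k.
\end{align*}
\end{thm}

Since $J_\e(0)=1/4$, we have $g_{\cF_k}(\e)=\min\{1/4,\e c_\e(k)/\vol(M)\}$. Writing
$s_k:=w(\cS_k)$, we therefore get
\begin{align}\label{eq:dey}
 \frac{2\sqrt2}{3}\,\bom_k=w(\cF_k)\leq s_k.
\end{align}

\begin{lem}[{Deformation lemma, \cite[Theorem A.4]{rab}}]\label{deform}
Let $g>0$, and let $U$ be a symmetric open set containing all critical points of
$J_\e$ at the level $g$. There are $\theta>0$ and an odd continuous map
$\eta:H^1\to H^1$ with the following properties: $J_\e\circ\eta\leq J_\e$; $\eta$
fixes every $u$ with $J_\e(u)<g/2$; and $J_\e(\eta(u))\leq g-\theta$ whenever
$u\notin U$ and $J_\e(u)\leq g+\theta$.
\end{lem}

\subsection{Heat semigroup and separation}
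Let $P_t:=e^{t\Delta}$. Nonnegativity of the Ricci curvature gives the following
estimates; see \cite{bgl} and \cite[Section 5]{led}.

\begin{lem}[Bakry-\'Emery, Bakry-Ledoux, Ledoux]\label{heat}
For $t>0$ and bounded $f\in H^1$ we have $|\nabla P_tf|\leq P_t|\nabla f|$ and
\begin{align*}
 \|\nabla P_tf\|_\infty\leq\frac{\|f\|_\infty}{\sqrt{2t}},\qquad
 \|f-P_tf\|_1\leq\sqrt{2t}\,\|\nabla f\|_1 .
\end{align*}
\end{lem}

We need E.~Milman's theorem \cite{mil11} in the form given by Funano
\cite[Proposition 2.12]{fun}.

\begin{thm}[E.~Milman]\label{milman}
There are Borel sets $A,B\subseteq M$ with $\mu(A)\geq1/4$, $\mu(B)\geq1/4$ and
$d(A,B)\geq 1/(5\sqrt{\lambda_1})$.
\end{thm}

\subsection{Gaussian matrices and the minimax theorem}

\begin{thm}[{Gordon \cite{gor}}]\label{gordon}
Let $\|\cdot\|$ be a seminorm on $\R^N$ with $\|y\|\leq\beta|y|$. Let $\zeta\in\R^N$
and the $N\times d$ matrix $\Gamma$ have independent standard Gaussian entries. Then
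\begin{align*}
 \E\min_{|x|=1}\|\Gamma x\|\geq\E\|\zeta\|-\beta\sqrt d,\qquad
 \E\max_{|x|=1}\|\Gamma x\|\leq\E\|\zeta\|+\beta\sqrt d.
\end{align*}
\end{thm}

\begin{thm}[{Fan \cite{fan}}]\label{fan}
Let $\mathcal G$ be a convex set and $\mathcal V$ a compact convex subset of a
Hausdorff topological vector space. If $\mathcal L:\mathcal G\times\mathcal V\to\R$
is affine in each variable and continuous in the second, then
$\min_{\mathcal V}\sup_{\mathcal G}\mathcal L=\sup_{\mathcal G}\min_{\mathcal V}\mathcal L$.
\end{thm}

\section{Proof of Theorem \ref{main}}\label{sec:main}
\subsection{A differential inequality for min-max values}
The zero function has energy $1/4$. The next theorem says that any definite
improvement on this trivial value, at a single scale $\e$, controls the sharp
interface limit.

\begin{thm}\label{key}
Let $\cF$ be admissible, let $\e>0$, and suppose that $g:=g_{\cF}(\e)<1/4$. Then
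\begin{align*}
 w(\cF)\leq\frac{g}{\e\,\bigl(1-(4g)^{1/3}\bigr)^3}.
\end{align*}
\end{thm}

The idea is as follows. The ratio $g_{\cF}(\e)/\e$ can grow as $\e$ decreases only
if critical points carry more potential energy than kinetic energy. The difference
of the two densities is called the discrepancy. We bound it by testing the
stress-energy tensor against the Hessian of a function whose Laplacian is the
centered energy density. The terms that are quadratic in the kinetic energy then
cancel exactly, by the Bochner formula. The stress-energy tensor is a standard tool
for this equation (see \cite{ht}), and the cancellation resembles Serre's
compensated integrability for divergence-free tensors \cite{serre}.

\begin{prop}\label{crit}
If $u$ is a critical point of $J_\e$ and $g:=J_\e(u)$, then
\begin{align*}
 \e^2D(u)\geq g\bigl(1-(4g)^{1/3}\bigr).
\end{align*}
\end{prop}

\begin{proof}
We may assume that (\ref{eq:ac}) holds. Put
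\begin{align*}
 a:=\frac{\e^2}{2}|\nabla u|^2,\qquad v:=1-u^2>0,\qquad b:=W(u)=\frac{v^2}{4},
\end{align*}
so that $g=\int(a+b)$. The first claim is Modica's inequality \cite{mod}, which was
extended to nonnegative Ricci curvature in \cite{fv}. We recall its proof.

\begin{claim}\label{cl1}
$a\leq b$.
\end{claim}
\begin{proof}
Write $u=\tanh(\phi/(\sqrt2\e))$. Then $\nabla u=v\nabla\phi/(\sqrt2\e)$ and
$a=b|\nabla\phi|^2$, and (\ref{eq:ac}) becomes
$\Delta\phi=\sqrt2\,\e^{-1}u(|\nabla\phi|^2-1)$. At a maximum point of
$|\nabla\phi|^2$ the Bochner formula gives
\begin{align*}
 0\geq\tfrac12\Delta|\nabla\phi|^2\geq\langle\nabla\phi,\nabla\Delta\phi\rangle
 =\e^{-2}v|\nabla\phi|^2(|\nabla\phi|^2-1).
\end{align*}
Hence $|\nabla\phi|\leq1$ everywhere.
\end{proof}

\begin{claim}\label{cl2}
$\int(b-a)(b+3a)\leq g^2$.
\end{claim}
\begin{proof}
By (\ref{eq:ac}), $\dv(\e^2\nabla u\otimes\nabla u)=\nabla(a+b)$. Let $f$ solve
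$\Delta f=a+b-g$. Integrating by parts twice, we obtain
\begin{align*}
 \|\Delta f\|_2^2=\int(a+b)\Delta f=\e^2\int\nabla^2f(\nabla u,\nabla u)
 \leq\|2a\|_2\,\|\nabla^2f\|_2,
\end{align*}
where the Hessian is measured in the Hilbert-Schmidt norm. The integrated Bochner
formula gives $\|\nabla^2f\|_2\leq\|\Delta f\|_2$. Therefore
\begin{align*}
 \int(a+b)^2-g^2=\|\Delta f\|_2^2\leq4\int a^2.
\end{align*}
Since $(a+b)^2-4a^2=(b-a)(b+3a)$, the claim follows.
\end{proof}

Multiplying (\ref{eq:ac}) by $u$ and integrating gives $2\int a=\int v(1-v)$. Hence
$\int v=\int(2a+4b)\leq4g$, that is, $\int\sqrt b\leq2g$. Put $\xi:=b-a$. By Claim
\ref{cl1} we have $0\leq\xi\leq b$, and by Claim \ref{cl2} we have
$\int\xi b\leq g^2$. H\"older's inequality now yields
\begin{align*}
 \int\xi\leq\Bigl(\int\xi b\Bigr)^{1/3}\Bigl(\int\frac{\xi}{\sqrt b}\Bigr)^{2/3}
 \leq g^{2/3}(2g)^{2/3}=g\,(4g)^{1/3}.
\end{align*}
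Since $\e^2D(u)=2\int a=g-\int\xi$, the proposition is proved.
\end{proof}

The function $g_{\cF}$ is nondecreasing and $g_{\cF}(\e)/\e^2$ is nonincreasing,
because the same holds for each $J_\e(u)$. Thus $g_{\cF}$ is locally Lipschitz on
$(0,\infty)$, and it is either everywhere positive or identically zero. The next
lemma is an instance of Struwe's monotonicity trick \cite{str}.

\begin{lem}\label{struwe}
Suppose that $g_{\cF}$ is positive and differentiable at $\e$. Then $J_\e$ has a
critical point $u$ with $J_\e(u)=g_{\cF}(\e)$ and $\e D(u)\leq g_{\cF}'(\e)$.
\end{lem}

\begin{proof}
Suppose not, and put $g:=g_{\cF}(\e)$. The set of critical points at the level $g$
is compact, possibly empty. So for some $\tau>0$ it lies in the symmetric open set
$U:=\{u\mid\e D(u)>g_{\cF}'(\e)+\tau\}$. Let $\theta$ and $\eta$ be given by Lemma
\ref{deform}, and note that $\eta(1)=1$.

For $\delta>0$ choose $K\in\cF$ with
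$\max_KJ_{\e+\delta}\leq g_{\cF}(\e+\delta)+\delta^2$. If $u\in K$ and
$J_\e(u)\geq g-\delta^2$, then
\begin{align*}
 \e\delta D(u)\leq J_{\e+\delta}(u)-J_\e(u)\leq g_{\cF}(\e+\delta)-g+2\delta^2 .
\end{align*}
When $\delta$ is small enough, every such $u$ satisfies $u\notin U$ and
$J_\e(u)\leq g+\theta$, and hence $J_\e(\eta(u))\leq g-\theta$. Every other $u\in K$
satisfies $J_\e(\eta(u))<g-\delta^2$. Thus $\max_{\eta(K)}J_\e<g$, which contradicts
$\eta(K)\in\cF$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
We may assume that $g_{\cF}>0$. For $0<s\leq\e$ put
$z(s):=(4g_{\cF}(s))^{1/3}\in(0,1)$. Lemma \ref{struwe} and Proposition \ref{crit}
give $sg_{\cF}'(s)\geq g_{\cF}(s)(1-z(s))$ for almost every $s\leq\e$. Equivalently,
\begin{align*}
 \frac{d}{ds}\log\frac{z}{1-z}\geq\frac1{3s}.
\end{align*}
Since $z$ is locally Lipschitz, the function $s^{-1}(z/(1-z))^3$ is nondecreasing on
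$(0,\e]$. Therefore
\begin{align*}
 \frac{4g_{\cF}(s)}{s}\leq\frac1s\Bigl(\frac{z(s)}{1-z(s)}\Bigr)^3
 \leq\frac{4g}{\e(1-z(\e))^3}.
\end{align*}
Letting $s\to0$ completes the proof.
\end{proof}

\begin{cor}\label{flat}
Let $\cF$ be admissible, $L>0$ and $0<\kappa<1$. Suppose that for some $K\in\cF$,
every $u\in K$ satisfies $D(u)\leq L^2$ and $\mu(|u|\geq1)\geq\kappa$. Then
$w(\cF)\leq108\,\kappa^{-7/2}L$.
\end{cor}

\begin{proof}
Put $\e:=\sqrt\kappa/(2L)$. On $T(K)$ we have
$4J_\e\leq2\e^2L^2+1-\kappa=1-\kappa/2$. Since $(1-\kappa/2)^{1/3}\leq1-\kappa/6$,
Theorem \ref{key} gives $w(\cF)\leq(4\e)^{-1}(6/\kappa)^3$.
\end{proof}

\subsection{The lower bound}
We smooth a min-max family by the heat semigroup. This is Ledoux's method
\cite{led}, which was applied to higher eigenvalues in \cite{fun}. We then use the
Borsuk-Ulam argument of \cite{gro88}.

\begin{lem}\label{smooth}
Let $\cF$ be admissible, $w(\cF)<w<\infty$ and $0<\kappa<1$. There are $K\in\cF$ and
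an odd continuous map $\Phi:H^1\to C^1(M)$ such that, for all $u\in K$,
\begin{align*}
 \|\nabla\Phi(u)\|_\infty\leq\frac{24w}{1-\kappa},\qquad
 \mu(|\Phi(u)|\geq1)\geq\kappa .
\end{align*}
\end{lem}

\begin{proof}
Choose $\e>0$ with $2\sqrt{\e w}\leq(1-\kappa)/4$ and $g_{\cF}(\e)<\e w$. Then
choose $K\in\cF$ with $\max_KJ_\e\leq\e w$. After truncation we may assume that
$|u|\leq1$ for all $u\in K$. Put $f:=(3u-u^3)/2$, so that $|u|\leq|f|\leq1$. From
$J_\e(u)\geq\e\int|\nabla u|\sqrt{2W(u)}$ we get
\begin{align*}
 \|\nabla f\|_1=\frac32\int(1-u^2)|\nabla u|\leq3w.
\end{align*}
We also have $\int(1-|f|)\leq\int(1-u^2)\leq2\sqrt{\e w}$. Define $t$ by
$\sqrt{2t}=(1-\kappa)/(12w)$. By Lemma \ref{heat},
\begin{align*}
 \int(1-|P_tf|)\leq2\sqrt{\e w}+3w\sqrt{2t}\leq\frac{1-\kappa}{2}.
\end{align*}
Markov's inequality gives $\mu(|P_tf|\geq1/2)\geq\kappa$. By Lemma \ref{heat} again,
$\Phi(u):=P_t(3T(u)-T(u)^3)$ has the required properties.
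\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
Let $\mu(A)\geq1/2$. The form $D(u)+\int_Au^2$ defines an equivalent Hilbert norm on
$H^1$, with respect to which the form $\int_Au^2$ is compact. By the spectral
theorem there is a bounded linear map $\ell:H^1\to\R^k$ such that
\begin{align*}
 D(u)\geq\lambda_k(M,A)\int_Au^2\qquad\text{whenever }\ell(u)=0.
\end{align*}
Apply Lemma \ref{smooth} with $\cF=\cF_k$, $w>w(\cF_k)$ and $\kappa=3/4$. Since
$\Phi(0)=0$, the set $K$ does not contain $0$, so its index is at least $k+1$. There
is thus no odd continuous map $K\to S^{k-1}$, and $\ell(\Phi(u))=0$ for some $u\in K$.
For this $u$ we have $D(\Phi(u))\leq(96w)^2$ and $\int_A\Phi(u)^2\geq1/4$. Hence
$\lambda_k(M,A)\leq(192w)^2$. By (\ref{eq:dey}),
\begin{align}\label{eq:lower}
 \sqrt{\Lambda_k}\leq192\,\bom_k .
\end{align}
In particular $\Lambda_k$ is finite.
\end{proof}

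\subsection{The upper bound}
We shall construct a family to which Corollary \ref{flat} applies. The construction
provides only $ck$ parameters, so we first show that the number of parameters can be
doubled at a bounded cost.

\begin{lem}\label{join}
We have $s_0=0$, $s_j\leq s_{j+1}$ and $s_{2j+1}\leq4s_j+C\sqrt{\lambda_1}$ for all
$j\geq0$.
\end{lem}

\begin{proof}
The first two statements follow from $\{1,-1\}\in\cS_0$ and $S^j\subset S^{j+1}$.

Let $A$ and $B$ be as in Theorem \ref{milman}, and put $r:=1/(5\sqrt{\lambda_1})$.
The functions
\begin{align*}
 T\bigl(2(d(\cdot,A)-\tau)/r\bigr),\qquad -r/2\leq\tau\leq\diam M+r/2,
\end{align*}
form a continuous path in $H^1$ from $1$ to $-1$. Each of them is $(2/r)$-Lipschitz.
It equals $1$ on $B$ if $\tau\leq r/2$, and equals $-1$ on $A$ if $\tau\geq r/2$.
Corollary \ref{flat} with $\kappa=1/4$ gives $w(\cP)\leq C\sqrt{\lambda_1}$.

Now let $x\mapsto u_x$ be any odd continuous map $S^j\to H^1$, and let
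$(\sigma_\tau)_{0\leq\tau\leq\pi/2}$ be any path from $1$ to $-1$. By truncation we
may assume that all these functions take values in $[-1,1]$. Write the points of
$S^{2j+1}$ as $(x\cos\tau,y\sin\tau)$ with $x,y\in S^j$, and assign to such a point
\begin{align*}
 U:=\theta u_x+(1-\theta)u_y,\qquad\theta:=(1+\sigma_\tau)/2 .
\end{align*}
We have $U=u_x$ at $\tau=0$ and $U=u_y$ at $\tau=\pi/2$. So this defines an odd map
$S^{2j+1}\to H^1$. It is continuous, because multiplication is $H^1$-continuous on
uniformly bounded functions. Moreover
\begin{align*}
 |\nabla U|&\leq\theta|\nabla u_x|+(1-\theta)|\nabla u_y|+|\nabla\sigma_\tau|,\\
 0\leq1-U^2&\leq\theta(1-u_x^2)+(1-\theta)(1-u_y^2)+(1-\sigma_\tau^2),
\end{align*}
where we used $\theta(1-\theta)(u_x-u_y)^2\leq1-\sigma_\tau^2$. Squaring and
integrating, we get $J_\e(U)\leq2J_\e(u_x)+2J_\e(u_y)+2J_\e(\sigma_\tau)$. Hence
$g_{\cS_{2j+1}}\leq4g_{\cS_j}+2g_{\cP}$, and the lemma follows.
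\end{proof}

We call $\psi_1,\dots,\psi_N\in H^1$ a \emph{Bessel family} if
$\psi_y:=\sum_iy_i\psi_i$ satisfies $\|\psi_y\|_2\leq|y|$ for all $y\in\R^N$. Its
\emph{density} is $\rho:=\sum_i\psi_i^2$. The next proof selects a random subspace,
as in V.~Milman's proof of Dvoretzky's theorem.

\begin{prop}\label{bessel}
Let $k\geq1$ and $\lambda\geq\lambda_1$. If some Bessel family satisfies
\begin{align*}
 \int\min\{\rho,k\}\geq\frac k{64},\qquad\sum_iD(\psi_i)\leq k\lambda,
\end{align*}
then $s_k\leq C\sqrt\lambda$.
\end{prop}

\begin{proof}
The set $G:=\{\rho\geq k/128\}$ satisfies $\mu(G)\geq1/128$. Put $\nu:=\mu|_G/\mu(G)$,
and for $p=1,2$ define a seminorm on $\R^N$ by
$\|y\|_{(p)}:=\|\psi_y/\sqrt\rho\|_{L^p(\nu)}$. The Bessel property gives
\begin{align*}
 \|y\|_{(1)}\leq\|y\|_{(2)}\leq128\,k^{-1/2}|y|.
\end{align*}
If $\zeta$ is a standard Gaussian vector, then $\psi_\zeta/\sqrt\rho$ is a standard
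Gaussian variable at each point of $G$. Hence $\E\|\zeta\|_{(1)}=\sqrt{2/\pi}$ and
$\E\|\zeta\|_{(2)}\leq1$.

Put $d:=\lfloor k/2560^2\rfloor$, and assume first that $d\geq1$. For an $N\times d$
standard Gaussian matrix $\Gamma$, set
\begin{align*}
 X:=\min_{|x|=1}\|\Gamma x\|_{(1)},\quad Y:=\max_{|x|=1}\|\Gamma x\|_{(2)},\quad
 Z:=\frac1{dk\lambda}\sum_{l=1}^dD(\psi_{\Gamma e_l}).
\end{align*}
Theorem \ref{gordon} gives $\E X\geq\sqrt{2/\pi}-1/20$ and $\E Y\leq21/20$. Also
$\E Z\leq1$. Thus $\E(X-Y/4-Z/4)>1/5$, and we can fix $\Gamma$ with
\begin{align*}
 X\geq\frac Y4+\frac Z4+\frac15 .
\end{align*}
For a unit vector $x\in\R^d$, the Paley-Zygmund inequality gives
\begin{align*}
 \nu\Bigl(\frac{|\psi_{\Gamma x}|}{\sqrt\rho}\geq\frac X2\Bigr)
 \geq\frac{X^2}{4Y^2}\geq\frac1{64}.
\end{align*}
Therefore $u_x:=2X^{-1}\sqrt{128/k}\;\psi_{\Gamma x}$ satisfies
$\mu(|u_x|\geq1)\geq2^{-13}$.

The nonnegative quadratic form $x\mapsto D(u_x)$ has trace
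$512\,d\lambda Z/X^2\leq Cd\lambda$, since $Z\leq4X$ and $X\geq1/5$. Hence there is a
subspace of dimension $j:=\lceil d/2\rceil$ on whose unit sphere
$D(u_x)\leq C\lambda$. Corollary \ref{flat} yields
\begin{align*}
 s_{j-1}\leq C\sqrt\lambda .
\end{align*}
If $d=0$, the same inequality holds with $j:=1$. In both cases $j\geq ck$. So
$2^mj\geq k+1$ for a universal integer $m$. Applying Lemma \ref{join} $m$ times and
using $\lambda_1\leq\lambda$, we obtain $s_k\leq s_{2^mj-1}\leq C\sqrt\lambda$.
\end{proof}

It remains to produce a Bessel family from a bound on $\Lambda_k$. We first pass from
masses to potentials.

\begin{lem}\label{potential}
Let $\lambda>4\Lambda_k$, and let $V\geq0$ be a bounded function with
$\int V\leq\lambda/16$. Then there is a $(k+1)$-dimensional subspace of $H^1$ on which
$D(f)+\int Vf^2\leq\lambda\int f^2$.
\end{lem}

\begin{proof}
Let $h$ minimize $D(h)+\int Vh^2+2\lambda\int W(h)$ over $H^1$. Replacing $h$ by
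$T(|h|)$, we may assume that $0\leq h\leq1$. Then
\begin{align}\label{eq:h}
 -\Delta h+Vh=\lambda h(1-h^2),
\end{align}
and in particular $h\in C^1(M)$. Comparison with the constant $1$ gives
$\frac\lambda2\int(1-h^2)^2\leq\int V\leq\lambda/16$. Hence $A:=\{h^2\geq1/2\}$ has
measure at least $1/2$, and so $\lambda_k(M,A)<\lambda/4$.

Choose a $(k+1)$-dimensional space $E\subset H^1$ such that
$D(u)<\frac\lambda4\int_Au^2$ for all nonzero $u\in E$. Testing (\ref{eq:h}) against
$hu^2$ shows that, for such $u$,
\begin{align*}
 D(hu)+\int(V-\lambda)(hu)^2&=\int h^2|\nabla u|^2-\lambda\int h^4u^2\\
 &\leq D(u)-\frac\lambda4\int_Au^2<0 .
\end{align*}
In particular $hu\neq0$, and $hE$ is the required subspace.
\end{proof}

We now use the duality between potentials and density matrices, which is familiar
from density functional theory \cite{lieb}.

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
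Fix $\lambda>4\Lambda_k$. Let $\mathcal G$ be the convex set of finite rank
self-adjoint operators $\gamma$ on $L^2(\mu)$ with $0\leq\gamma\leq1$ and with range
in $H^1$. Write $\gamma=\sum_i\gamma_i\phi_i\otimes\phi_i$ with $\phi_i\in H^1$
orthonormal in $L^2(\mu)$. The functions $\psi_i:=\sqrt{\gamma_i}\phi_i$ form a Bessel
family. Its density $\rho_\gamma\in L^1$ and its energy
$D(\gamma):=\sum_iD(\psi_i)$ depend linearly on $\gamma$.

Let $\mathcal V:=\{V\in L^\infty\mid0\leq V\leq2\lambda\}$, with the weak$^*$ topology,
and put
\begin{align*}
 \mathcal L(\gamma,V):=\int(2\lambda-V)\rho_\gamma-D(\gamma)+k\int V.
\end{align*}
If $\int V>\lambda/16$, then $\mathcal L(0,V)>k\lambda/16$. If $\int V\leq\lambda/16$,
let $\gamma$ be the orthogonal projection onto the subspace given by Lemma
\ref{potential}. Then $\mathcal L(\gamma,V)\geq(k+1)\lambda$. Thus
$\min_V\sup_\gamma\mathcal L\geq k\lambda/16$. By Theorem \ref{fan} there is
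$\gamma\in\mathcal G$ with
\begin{align*}
 \frac{k\lambda}{32}\leq\min_{V\in\mathcal V}\mathcal L(\gamma,V)
 =2\lambda\int\min\{\rho_\gamma,k\}-D(\gamma).
\end{align*}
It follows that $\int\min\{\rho_\gamma,k\}\geq k/64$ and $D(\gamma)\leq2k\lambda$.
Since $\lambda>\Lambda_k\geq\lambda_1$, Proposition \ref{bessel} applies with $2\lambda$
in place of $\lambda$. Letting $\lambda$ decrease to $4\Lambda_k$, we get
\begin{align}\label{eq:upper}
 s_k\leq C\sqrt{\Lambda_k}.
\end{align}
Together with (\ref{eq:dey}), this proves Theorem \ref{main}.
\end{proof}

\section{Proof of Theorem \ref{conc}}\label{sec:conc}
By (\ref{eq:dey}), (\ref{eq:lower}) and (\ref{eq:upper}), we have
$c\,\bom_k\leq s_k\leq C\,\bom_k$. So it suffices to prove the theorem with $s_k$ in
place of $\bom_k$.

Apply Lemma \ref{smooth} with $\cF=\cS_k$ and $w>s_k$. After division by
$24w/(1-\kappa)$, the resulting functions form an odd continuous family of
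$1$-Lipschitz functions over $S^k$. This shows that
\begin{align*}
 r_k(M;\kappa)\geq\frac{1-\kappa}{24s_k}.
\end{align*}

Conversely, let $r$ and $(f_x)_{x\in S^k}$ be as in the definition of $r_k(M;\kappa)$.
For $t>0$ the map $x\mapsto P_tf_x$ is odd and continuous into $H^1$, and each $P_tf_x$
is $1$-Lipschitz by Lemma \ref{heat}. For small $t$ we have
$\|P_tf_x-f_x\|_\infty\leq r/2$ for all $x$. Corollary \ref{flat}, applied to the
functions $2P_tf_x/r$ with $L=2/r$, gives $s_k\leq216\,\kappa^{-7/2}/r$. Hence
\begin{align*}
 r_k(M;\kappa)\leq\frac{216}{\kappa^{7/2}s_k},
\end{align*}
and the proof is complete. \qed

\section{Applications and an example}\label{sec:app}

\begin{proof}[Proof of Corollary \ref{homog}]
The lower bound follows from (\ref{eq:lower}) and $\Lambda_k\geq\lambda_k$. For the
upper bound, let $\phi_1,\dots,\phi_m$ be an orthonormal basis of the sum of all
eigenspaces with eigenvalue at most $\lambda_k$. Then $m\geq k+1$. The function
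$\sum_i\phi_i^2$ is invariant under isometries, so it is identically $m$. Thus the
functions $\sqrt{k/m}\,\phi_i$ form a Bessel family of density $k$ and of total energy
at most $k\lambda_k$. Apply Proposition \ref{bessel} and (\ref{eq:dey}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{volume}]
Let $p_t(x,y)$ be the heat kernel with respect to the Riemannian volume. Put
$q:=\vol(M)p_t$, and let $S$ be the integral operator on $L^2(\mu)$ with kernel
$\sqrt q$. We first estimate its norm.

Fix $x$ and write $d:=d(x,\cdot)$. Since $\Delta d^2\leq2n$ in the distributional
sense, the function $(1-s/2t)^{-n/2}\exp(d^2/(8t-4s))$ is a supersolution of the heat
equation for $0\leq s\leq t$. Hence $\int p_t(x,\cdot)e^{d^2/8t}d\vol\leq2^{n/2}$. By
Bishop's comparison theorem, $\int e^{-d^2/8t}d\vol\leq(8\pi t)^{n/2}$. The Schur test
and the Cauchy-Schwarz inequality now give
\begin{align*}
 \|S\|^2\leq\frac1{\vol(M)}\max_x\Bigl(\int\sqrt{p_t(x,\cdot)}\,d\vol\Bigr)^2
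 \leq\frac{(16\pi t)^{n/2}}{\vol(M)}.
\end{align*}
Choose $t$ so that the right-hand side equals $1/(2k)$.

Let $(e_i)$ be an orthonormal basis of $L^2(\mu)$, and put $\psi_i:=\sqrt{2k}\,Se_i$.
Every finite subfamily is a Bessel family, and $\sum_i\psi_i^2=2k$ everywhere. The
Li-Yau inequality $|\nabla\log p_t|^2-\partial_t\log p_t\leq n/2t$ (see \cite{ly})
implies
\begin{align*}
 \sum_iD(\psi_i)=\frac k2\iint\frac{|\nabla_xq|^2}{q}\,d\mu\,d\mu\leq k\lambda,
 \qquad\lambda:=\frac n{4t}.
\end{align*}
Since $\sum_i(\int\psi_i)^2=2k\|S1\|_2^2\leq1$, the Poincar\'e inequality gives
$(2k-1)\lambda_1\leq k\lambda$, and so $\lambda_1\leq\lambda$. Proposition
\ref{bessel}, applied to a large finite subfamily, and (\ref{eq:dey}) yield
\begin{align*}
 \bom_k\leq C\sqrt\lambda=C\sqrt{4\pi n}\,\bigl(2k/\vol(M)\bigr)^{1/n}.
\end{align*}
This is the first assertion. The second follows from $\bom_k\geq c\sqrt{\lambda_k}$
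and Weyl's law
\begin{align*}
 \sqrt{\lambda_k}\sim2\pi\bigl(k/(|B^n|\vol(M))\bigr)^{1/n},
\end{align*}
because the volume of the Euclidean unit ball satisfies $|B^n|^{-1/n}\geq c\sqrt n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stable}]
Composing a family of $1$-Lipschitz functions on $N$ with $F$ and dividing by $L$
shows that $r_k(M;1/4)\geq r_k(N;3/4)/L$. Now apply Theorem \ref{conc} to both
manifolds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{example}]
Put $\delta:=n^{-2}$. Let $f$ be a smooth concave function on $[0,2]$ which equals
$r/\delta$ near $r=0$ and $(2-r)/\delta$ near $r=2$. The metric
\begin{align*}
 dr^2+\delta^2f(r)^2\,ds^2_{S^{n-1}}
\end{align*}
on $M=S^n$ is smooth and has nonnegative sectional curvature. We can choose $f$ as
close to $\min\{r,2-r\}$ in the uniform norm as we wish. We take it close enough,
depending on $n$, for the estimates below.

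Divide $[1/2,1]$ into $n+1$ equal intervals. On each of them the volume density
$f^{n-1}$ varies by a factor of at most $3$. Sine functions of $r$ supported in these
intervals give $\lambda_n\leq Cn^2$.

Next let $A:=\{|r-1|\leq1/n\}$. Its measure is close to $1-(1-1/n)^n$, so
$\mu(A)\geq1/2$. Discarding the energy outside $A$ shows that $\lambda_n(M,A)$ is at
least the $n$-th Neumann eigenvalue of $A$. On $A$ we have $f\leq2$ and
$1/3\leq f^{n-1}\leq2$. So this eigenvalue is at least $1/24$ times the $n$-th Neumann
eigenvalue of the product of an interval of length $2/n$ with a round
$(n-1)$-sphere of radius $\delta$. The latter is at least
\begin{align*}
 \min\{(\pi n^2/2)^2,\ (n-1)\delta^{-2}\}\geq n^4 .
\end{align*}
Hence $\Lambda_n\geq n^4/24$, and (\ref{eq:lower}) gives
$\bom_n\geq cn^2\geq cn\sqrt{\lambda_n}$.
\end{proof}

\section{Questions}\label{sec:q}
The definition of $\Lambda_k$ involves a supremum over sets. It would be useful to
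read it off directly from an orthonormal basis $(\phi_i)$ of eigenfunctions. Put
$N_x(\lambda):=\sum_{\lambda_i\leq\lambda}\phi_i(x)^2$.

\begin{quest}
Under nonnegative Ricci curvature, is $\Lambda_k$ equivalent, up to universal
constants, to the least $\lambda$ such that $N_x(\lambda)\geq k+1$ on a set of measure
at least $1/2$?
\end{quest}

Corollary \ref{homog} and Theorem \ref{main} give a positive answer for homogeneous
manifolds, where $N_x(\lambda)$ does not depend on $x$.

Claim \ref{cl2} relies on an exact cancellation. When the Ricci curvature is only
bounded below by a negative constant, the Bochner formula contributes an error term
that we have not controlled.

\begin{quest}
What is the dimension-free form of Theorem \ref{main} under a negative lower bound on
the Ricci curvature?
\end{quest}

Finally, maximal eigenvalues of surfaces have been characterized by min-max
constructions for harmonic maps \cite{ks}, and Theorem \ref{main} is a relation of a
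similar kind for hypersurfaces.

\begin{quest}
Under nonnegative sectional curvature, are the widths in codimension $q\geq2$
determined by a linear eigenvalue problem, up to constants depending only on $q$?
\end{quest}

\end{document}
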